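\documentclass{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{convention}{Convention}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}

\title{Finitely presented residually finite groups whose finiteness cannot be decided}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that no algorithm decides whether a finitely presented residually finite group is finite. In particular, finiteness cannot be recognized from a finite presentation together with a solution to the word problem.
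\end{abstract}

\section{Introduction}

The purpose of this paper is to give a negative answer to the following question.
\begin{quote}
Question 1. Is there an algorithm which, given a finite presentation of a group and a solution to its word problem, decides whether the group is finite?
\end{quote}
The question belongs to the study of recognition problems \emph{modulo the word problem}, developed by Groves, Manning and Wilton \cite{GW,GMW} and by Rauzy \cite{rauzy}. To our knowledge it has remained open.

A group is \emph{residually finite} if each non-trivial element survives in some finite quotient. One algorithm, due to McKinsey \cite{mckinsey}, solves the word problem in all finitely presented residually finite groups: it lists the consequences of the relations and the finite quotients in parallel. So a finite presentation of such a group comes with a solution to its word problem.

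By the theorem of Adian and Rabin \cite{adian,rabin}, a finite presentation alone does not reveal whether a group is trivial, finite, abelian or free. A solution to the word problem changes the picture. Triviality and commutativity become obviously decidable. Freeness becomes decidable as well \cite{GW}, and so does being the fundamental group of a closed geometric $3$-manifold, or of a spherical one \cite{GMW}. In the other direction, Bridson and Wilton \cite{BW} showed that the existence of a non-trivial finite quotient remains undecidable. Their groups are torsion-free, and among torsion-free groups finiteness is just triviality.

The result closest to Question 1 is due to Lockhart \cite{lockhart}; see also the discussion in \cite{rauzy}. She showed that finiteness cannot be recognized from a word problem algorithm when no finite presentation is supplied. Her examples are cyclic groups, for which a finite presentation would give the answer at once. Nor can Higman's embedding theorem supply the missing presentation, since passing to an overgroup does not preserve finiteness.

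Our main result is the following. Turing machines are run on the empty tape and make at least one step.

\begin{theorem}\label{main}
There is an algorithm that turns a Turing machine $M$ into a finite presentation of a residually finite group $G_M$ with the following properties.
\begin{enumerate}
\item[(1)] If $M$ halts at step $h$, then $G_M$ is finite, of order at least $h$.
\item[(2)] If $M$ does not halt, then $G_M$ contains $\SL_5(\F[t])$ and every finite group.
\end{enumerate}
Hence the answer to Question 1 is negative, even for residually finite groups.
\end{theorem}

The group $\SL_5(\F[t])$ has non-abelian free subgroups. A finitely generated group that is linear, hyperbolic or virtually torsion-free has elements of only finitely many prime orders. Theorem \ref{main} therefore has the following consequence.

\begin{corollary}
For finitely presented residually finite groups, each of these properties is undecidable: being periodic, amenable, virtually solvable, virtually torsion-free, linear, hyperbolic.
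\end{corollary}

Our starting point is Darbinyan's solution of Collins' embedding problem \cite{darbinyan}. There, a number that enters a recursively enumerable set at stage $i$ contributes a relation with exponent $2^i$ or $3^i$. Short words cannot detect such a relation, so the word problem stays decidable while the group records an undecidable event. We use this delay to record the event in the order of the group. The group $G_M$ acts faithfully on vector spaces spanned by the cells of finite tiled rectangles, and a halt at step $h$ removes only rectangles much larger than $h$. The main work is to make all the late relations, including those that make the group finite, follow from finitely many relations written down in advance.

Darbinyan applies the delay to a pair of disjoint recursively enumerable sets that are \emph{recursively inseparable}: no recursive set contains one of them and misses the other. Such a pair gives here a result in which the algorithm may answer as it likes on infinite groups.

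\begin{theorem}\label{insep}
No algorithm halts on every pair of finite presentations of residually finite groups and, whenever both groups are finite, tells whether the first has smaller order than the second.
\end{theorem}

Several other ideas are borrowed. Our tile sets are a variant of the self-simulating tile sets of Durand, Romashchenko and Shen \cite{DRS}, and the frames below resemble the slots of \cite{DR}. Steinberg groups of finitely presented algebras were recently used to build an infinite finitely presented periodic group, which was then shown to be residually finite \cite{OA1,OA2}. We also pass from an algebra to its Steinberg group, but we use no result of those papers. The cutting argument in Lemma \ref{inj} follows the pattern of bounded $K$-theory \cite{PW} and of the index of a quantum walk \cite{GNVW}.

\section{Steinberg groups of finitely presented rings}

Let $A$ be an associative ring with $1$. The Steinberg group $\St_5(A)$ has generators $s_{ij}(a)$, where $a\in A$ and $1\le i\ne j\le5$, and relations
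\begin{gather*}
s_{ij}(a)s_{ij}(b)=s_{ij}(a+b),\qquad [s_{ij}(a),s_{jl}(b)]=s_{il}(ab)\quad(i\neq l),\\
[s_{ij}(a),s_{kl}(b)]=1\quad(j\ne k,\ i\ne l).
\end{gather*}
Sending the generators to elementary matrices defines $\pi:\St_5(A)\to\GL_5(A)$. We need two known facts.

\begin{thm}[{\cite[Theorem 3]{KM}}]\label{KM}
If $A$ is a finitely presented ring, then $\St_5(A)$ is a finitely presented group.
\end{thm}

\begin{thm}\label{ss}
If $B$ is a finite direct product of full matrix algebras over $\F$, then $\pi:\St_5(B)\to\GL_5(B)$ is an isomorphism.
\end{thm}

\begin{remark}
Surjectivity in Theorem \ref{ss} is Gaussian elimination over $\F$. Since $B$ has stable rank $1$, the kernel embeds in $K_2(B)$ by injective stability \cite{vdK}. The group $K_2(B)$ is trivial because $K_2$ is Morita invariant, respects finite products and vanishes on finite fields \cite[Chapter III]{weibel}.
\end{remark}

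\begin{lemma}\label{eff}
From a finite presentation of an $\F$-algebra $R$ one can compute an integer $\nu\geq 1$ and a finite presentation of $\St_5(\Mat_\nu(R))$.
\end{lemma}
\begin{proof}
Let $r_1,\dots,r_\nu$ be the generators of $R$. The algebra $\Mat_\nu(R)$ is generated by a cyclic permutation matrix, a diagonal matrix unit, and $\mathrm{diag}(r_1,\dots,r_\nu)$. Tietze transformations thus give a presentation $\Mat_\nu(R)=F/(f_1,\dots,f_m)$, where $F=\F\langle a,b,c\rangle$ is the free algebra.

By Theorem \ref{KM} we may fix, once and for all, a finite presentation of $\St_5(F)$ on the generators $s_{ij}(1)$, $s_{ij}(a)$, $s_{ij}(b)$, $s_{ij}(c)$. The Steinberg relations let us write each $s_{ij}(f_k)$ as a word in these generators. Add these words as relators. In the resulting group, the $f\in F$ for which all $s_{ij}(f)$ are trivial form an ideal. So this group is $\St_5(F/(f_1,\dots,f_m))$.
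\end{proof}

\begin{lemma}\label{comm}
Let $a,b,e\in A$, where $e^2=e$, $b=ebe$ and $ae=ea=0$. Then every $s_{ij}(a)$ commutes with every $s_{kl}(b)$.
\end{lemma}
\begin{proof}
As $ab=ba=0$, this follows from the relations unless $(k,l)=(j,i)$. In that case $s_{ji}(b)=[s_{jm}(b),s_{mi}(e)]$ for $m\notin\{i,j\}$, and $s_{ij}(a)$ commutes with both entries.
\end{proof}

\section{The construction}

We first attach a finitely presented algebra $R(\tau)$ to any tile set $\tau$. Then we build tile sets from $M$ and identify their algebras. The group $G_M$ will be the Steinberg group of a matrix ring over one of them.

\paragraph{The algebra of a tile set.}
A \emph{tile} $t$ is a quadruple of colours $W(t)$, $E(t)$, $S(t)$, $N(t)$, placed on the four sides of a unit square. Every colour is declared either \emph{open} or \emph{closed}. A \emph{rectangle} is a product of two non-empty intervals of $\Z$, finite or infinite. A \emph{tiling} by a finite tile set $\tau$ puts a tile of $\tau$ in each cell of a rectangle, so that adjacent tiles agree on their common edge, and an edge is closed exactly when it lies on the boundary of the rectangle.

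The $\F$-algebra $R(\tau)$ has generators $x,x^*,y,y^*$ and $e_t$ for $t\in\tau$. For a colour $c$ let $W_c$ be the sum of the $e_t$ with $W(t)=c$, and define $E_c,S_c,N_c$ likewise. The relations are as follows.
\begin{enumerate}
\item[(R1)] The $e_t$ are orthogonal idempotents with sum $1$.
\item[(R2)] $xx^*x=x$, \ $x^*xx^*=x^*$, \ $x^*x=\sum_{c\text{ open}}E_c$, \ $xx^*=\sum_{c\text{ open}}W_c$, and for each colour $c$, \ $xE_c=W_cx$ and $E_cx^*=x^*W_c$. The same relations hold with $y,N_c,S_c$ in place of $x,E_c,W_c$.
\item[(R3)] Both $x$ and $x^*$ commute with both $y$ and $y^*$.
\end{enumerate}
The symbol $*$ extends to an anti-automorphism of order at most two that fixes each $e_t$. For $p=(i,j)\in\Z^2$ put
$$u_p=x^iy^j,\qquad e_t(p)=u_p^*e_tu_p,$$
where negative powers of $x$ and $y$ stand for powers of $x^*$ and $y^*$.

A tiling $\omega$ gives a module $V_\omega$ with basis $\delta_q$ indexed by its cells. The idempotent $e_t$ projects onto the cells carrying $t$. The elements $x,x^*,y,y^*$ move a cell one step right, left, up and down, and give $0$ if that step leaves the rectangle. Thus $e_t(p)$ projects onto the cells $q$ with $\omega(q+p)=t$.

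\begin{convention}
Distances in $\Z^2$ are taken in the maximum norm, and neighbourhoods in tilings are compared up to translation. A function of a cell is \emph{local} if it depends only on a neighbourhood of bounded radius. A \emph{local operator} is a family of linear operators on the spaces $V_\omega$ such that the coefficient from $\delta_q$ to $\delta_{q+p}$ is, for each $p$, a local function of $q$, and is zero when $|p|$ exceeds some bound. That bound is the \emph{range} of the operator.
\end{convention}

\begin{lemma}\label{faithful}
If the elements $e_t(p)$ commute pairwise, then the action on the modules $V_\omega$ identifies $R(\tau)$ with the algebra of local operators.
\end{lemma}
\begin{proof}
The image is the algebra of local operators, because the indicator of any neighbourhood is a polynomial in the $e_t(p)$. We must show that the action is faithful.

Let $D$ be the commutative subalgebra generated by the $e_t(p)$. It contains all $u_p^*u_p$ and $u_pu_p^*$. Induction on the exponents gives $u_pu_p^*u_p=u_p$. Hence, for fixed $p$, the $e_t(p)$ are orthogonal idempotents with sum $u_p^*u_p$, and $D$ is a Boolean ring.

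The element $x^*e_t(p)x$ equals $e_t(p+(1,0))$, possibly multiplied by $x^*x$. The map $d\mapsto x^*dx$ is multiplicative on $D$, as $xx^*\in D$. So $x^*Dx\subseteq D$, and $Dx=xx^*Dx\subseteq xD$. The same holds for $x^*,y,y^*$. It follows that every $r\in R(\tau)$ is a finite sum $\sum_p u_pd_p$ with $d_p\in u_p^*u_pD$.

Let $r\ne0$. Choose $p_0$ with $d_{p_0}\neq0$ and a homomorphism $\chi:D\to\F$ with $\chi(d_{p_0})=1$. Put $\Omega=\{q:\chi(u_q^*u_q)=1\}$. The idempotent $u_{(i,j)}^*u_{(i,j)}$ is the product of those for $(i,0)$ and $(0,j)$, and these decrease as $|i|$ and $|j|$ grow. So $\Omega$ is a rectangle containing $0$ and $p_0$. For $q\in\Omega$ let $\omega(q)$ be the unique $t$ with $\chi(e_t(q))=1$.

Let $q'=q+(1,0)$. Then $u_{q'}=xu_q$ or $u_q=x^*u_{q'}$. In both cases (R2) gives $u_q^*E_cu_q=u_{q'}^*W_cu_{q'}$ for open $c$, and shows that the edge between $q$ and $q'$ is open if both cells lie in $\Omega$. The same holds vertically, so $\omega$ is a tiling. The algebra $D$ acts on $\delta_0\in V_\omega$ through $\chi$. Hence the coefficient of $\delta_{p_0}$ in $r\delta_0$ is $1$.
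\end{proof}

The hypothesis of Lemma \ref{faithful} is an infinite list of relations. We now design tile sets for which it follows from (R1)--(R3).

\paragraph{The tile sets.}
Fix a deterministic universal one-tape machine $U$ with polynomial overhead. Its input consists of four binary strings of equal length, written on four tracks, followed by a string $\sigma$ that begins with a program. It runs this program on the whole input, and it accepts by stopping on the first tape cell in an accepting state. The next lemma is the Cook--Levin tableau.

\begin{lemma}\label{cook}
There are a finite set $\Sigma$ and maps $\beta^W,\beta^E,\beta^S,\beta^N:\Sigma\to\{0,1\}$ with the following property. Given a string $\sigma$ and integers $\ell\ge1$ and $T>\ell+|\sigma|$, there are sets $C_{ij}\subseteq\Sigma\times\Sigma$, $1\le i,j\le T^2$, such that:
\begin{enumerate}
\item[(1)] $C_{ij}$ is computable in polynomial time from $\sigma$ and the binary numbers $\ell,T,i,j$, and $C_{ii}$ lies in the diagonal.
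\item[(2)] Call $(z_1,\dots,z_{T^2})$ a \emph{solution} if $(z_i,z_j)\in C_{ij}$ for all $i,j$. Applying the four maps to $z_1,\dots,z_\ell$ gives a bijection from the solutions onto the quadruples of $\ell$-bit strings that $U$ accepts, given $\sigma$, in fewer than $T$ steps.
\end{enumerate}
\end{lemma}
\begin{proof}
For $0\le a,b<T$, let $z_{bT+a+1}$ record the tape cells $a-1,a,a+1$ at time $b$, including the head and its state. Use an end marker for the cells $-1$ and $T$. The form of the initial tape, the agreement of overlapping records, the transition rule and final acceptance are all conditions on one or two variables. The four maps read the tracks of the middle cell. A solution is determined by the input because $U$ is deterministic.
\end{proof}

We define tile sets $\tau_0,\tau_1,\dots$ from $M$, a program $\Pi$ and an integer $d\ge1$; the last two are chosen below. Put
$$T_k=2^{d+k},\qquad Q_k=T_k^2+2,\qquad \ell_k=c_0(d+k),$$
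where $c_0$ is a large absolute constant. Let $\sigma_k$ encode $(\Pi,M,d,k+1)$, with the numbers in unary.

If $M$ halts within $k$ steps, then $\tau_k$ is empty. We also let it be empty if $T_k\le\ell_{k+1}+|\sigma_k|$, which our choice of $d$ will exclude. Otherwise let $C_{ij}$ be given by Lemma \ref{cook} for $\sigma_k,\ell_{k+1},T_k$, and write $Q=Q_k$. Let $\beta^W_j$ be $\beta^W$ for $j\le\ell_{k+1}$ and the zero map for larger $j$; similarly for $E,S,N$. The set $\tau_k$ consists of plain tiles and frame tiles.

A \emph{plain tile} has a \emph{position} $(i,j)\in\{0,\dots,Q-1\}^2$. An index is \emph{inner} if it lies between $1$ and $Q-2$. Each edge of the tile carries a \emph{plain colour}. This consists of the name of that edge in the grid $(\Z/Q)^2$, a \emph{value} in $\Sigma\sqcup\{0,1\}$, and a \emph{flag} saying whether the colour is open or closed. The rules are as follows.
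\begin{enumerate}
\item[(a)] Let $i$ and $j$ be inner. For some $(z,z')\in C_{ij}$, the $S$ and $N$ values are $z$ and the $W$ and $E$ values are $z'$, with four exceptions. The $W$ value is $\beta^W_j(z')$ if $i=1$, and the $E$ value is $\beta^E_j(z')$ if $i=Q-2$. The $S$ value is $\beta^S_i(z)$ if $j=1$, and the $N$ value is $\beta^N_i(z)$ if $j=Q-2$.
\item[(b)] If only $j$ is inner, the $W$ and $E$ values are the same bit and the other two values are $0$. If only $i$ is inner, the $S$ and $N$ values are the same bit and the other two are $0$. If neither is inner, all values are $0$.
\item[(c)] Edges in the interior of the square $\{0,\dots,Q-1\}^2$ are open. A boundary edge at an end of row $1$ or column $1$ is closed exactly when its value is $1$. Other boundary edges may have either flag.
\end{enumerate}
So the variable $z_j$ runs along both row $j$ and column $j$, and any two variables meet in some tile.

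A \emph{block} is a $2\times2$ array of plain tiles in which the common edges match and are open, and the two edges on each outer side have the same flag. By (c), opposite sides of a block are not both closed. Enlarge a block $b$ to a rectangle by adding one row or column on each open side. The new cells form the \emph{frame} of $b$. The frame is connected and contains a full row and a full column.

Colour the remaining edges of this rectangle as follows. An edge $\varepsilon$ between two frame cells gets the open colour $(b,\varepsilon)$. A boundary edge of a frame cell gets a fixed closed colour $\bot$. The tiles that appear in the frame cells, as $b$ runs over all blocks, are the \emph{frame tiles}. The whole rectangle is a tiling $\omega_b$, called a \emph{framed block}. Note that a frame tile has at most one plain colour.

Each colour of $\tau_k$ takes $O(d+k)$ bits to describe. We identify the colours with strings of length $\ell_k$, in a straightforward way, so that the first bit is $1$ exactly for closed colours. There is then a single algorithm that decides, from $(\Pi,M,d,k)$ and four strings, whether these form a tile of $\tau_k$. It runs $M$ for $k$ steps and checks a bounded number of conditions, using Lemma \ref{cook}(1). It treats $\Pi$ only as a string, and its running time is polynomial in $|\Pi|+|M|+d+k$.

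Let $\Pi$ be the program of this algorithm. The time that $U$ needs to test membership in $\tau_{k+1}$, and also the number $\ell_{k+1}+|\sigma_k|$, are now bounded by a fixed polynomial in $|M|+d+k$. Choose $d$, computably from $M$, so that this bound is less than $2^{d+k}$ for all $k\geq0$. By Lemma \ref{cook}(2), \emph{the solutions of the system $(C_{ij})$ used in $\tau_k$ correspond bijectively to the tiles of $\tau_{k+1}$.}

For $t\in\tau_{k+1}$ let $\hat t$ be the $Q\times Q$ array of plain tiles of $\tau_k$ that carries the corresponding solution, with each side entirely open or entirely closed, as that side of $t$ is. The values along a side of $\hat t$ spell the colour of that side of $t$. So the \emph{substitution} $t\mapsto\hat t$ turns tilings by $\tau_{k+1}$ into tilings by $\tau_k$.

Conversely, every tiling by plain tiles of $\tau_k$ arises in this way from a unique tiling by $\tau_{k+1}$. Indeed, by (c) its rectangle is a union of full $Q\times Q$ squares. By (a) and (b) each square carries a solution. The flags along a side of a square agree because the domain is a rectangle.

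\begin{lemma}\label{frame}
Let $b$ be a block of $\tau_k$. Let $q_0$ be a cell where a full row and a full column of its frame meet, and let $f$ be the tile at $q_0$. If $V$ is an $R(\tau_k)$-module and $v\in e_fV$, then $\delta_q\mapsto v_q:=u_{q-q_0}v$ is a module homomorphism $V_{\omega_b}\to V$.
\end{lemma}
\begin{proof}
Say that a vector \emph{has} a property of tiles if it is fixed by the sum of the $e_t$ over the tiles with that property. By (R1), a vector that has two properties has their conjunction. By (R2), if $v'$ has an open $E$ colour $c$, then $xv'$ has $W$ colour $c$ and $x^*xv'=v'$. The same holds in the other three directions.

A colour $(b,\varepsilon)$ on a given side determines the tile. Hence $v_q$ has the tile $\omega_b(q)$ for all $q$ in the row and in the column through $q_0$. By (R3), $x^*x$ and $xx^*$ commute with vertical moves, and $y^*y$ and $yy^*$ commute with horizontal moves. So every $v_q$ has the same flags as $\omega_b(q)$, and $x,x^*,y,y^*$ act on the $v_q$ as they do on the $\delta_q$. In particular, known colours pass across interior edges in both directions. As the frame is connected, $v_q$ has the tile $\omega_b(q)$ for every frame cell $q$.

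The vector at the cell of $b$ diagonally next to $q_0$ has two plain colours, so it has a plain tile. The same argument then applies to the two adjacent cells of $b$, and then to the fourth. Their positions are determined by the names of the edges.

It remains to find the values. Consider a row of $b$ and the three vertical edges in it. A plain tile has equal $W$ and $E$ values unless its column is $1$ or $Q-2$, and these two columns are not adjacent. So if both outer edges touch the frame, one of the two tiles copies a known value to the middle edge. If the left side of $b$ is closed, then $b$ occupies columns $0$ and $1$, its right side touches the frame, and (a) and (b) determine the values from right to left. A closed right side, and the columns of $b$, are treated in the same way. Thus every $v_q$ has the tile $\omega_b(q)$.
\end{proof}

Any frame tile of $b$ is joined to $f$ by a chain of edges with colours $(b,\varepsilon)$. This has two consequences. First, its idempotent lies in the ideal generated by $e_f$. Second, by Lemma \ref{frame} applied to $V=V_\omega$, a tiling $\omega$ that contains a frame tile is a framed block.

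\begin{lemma}\label{commute}
For every $k$, the elements $e_t(p)$ of $R(\tau_k)$ commute pairwise.
\end{lemma}
\begin{proof}
Write $R=R(\tau_k)$ and $Q=Q_k$. We may assume that $\tau_k$ is not empty.

\emph{Step 1: removing the frames.} Apply Lemma \ref{frame} to $V=R$ and $v=e_f$. It shows that $Re_f$ is spanned by the $v_q$. So the ideal $I_b=Re_fR$ is spanned by the products $v_qv_{q'}^*$. The tile $f$ occurs only once in $\omega_b$, so $v_{q'}^*v_q$ is $e_f$ if $q=q'$ and $0$ otherwise. Hence $\sum_qv_qv_q^*$ is an identity element of $I_b$. Also $I_bI_{b'}=0$ for $b\neq b'$, since $f$ does not occur in $\omega_{b'}$. Therefore $I=\sum_bI_b$ has an identity element.

Let $\gamma$ be the additive commutator of two elements $e_t(p)$. It annihilates each $V_{\omega_b}$, so $\gamma I=0$. If also $\gamma\in I$, then $\gamma=0$. It thus suffices to prove commutativity on modules $V$ on which the idempotents of all frame tiles vanish.

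\emph{Step 2: passing to the next level.} Such a module is the direct sum of subspaces $V_q$ indexed by the positions $q$. The element $x$ maps $V_{(i,j)}$ to $V_{(i+1,j)}$, indices being taken modulo $Q$. For $i<Q-1$ this map is bijective, with inverse $x^*$. The same holds for $y$.

Identify each $V_q$ with $V'=V_{(0,0)}$ by means of $u_q$. Moves inside the square then become identity maps. By (R3), the moves across its sides become the restrictions $X,X^*,Y,Y^*$ to $V'$ of the $Q$-th powers of $x,x^*,y,y^*$. They do not depend on the row or column in which the side is crossed.

By an \emph{observable} we mean a finite family of orthogonal projections of $V'$ with sum $1$, indexed by its possible values. Each position $q$ gives an observable, the tile at $q$. By (R2), the tiles on the two sides of an interior edge give the same observable for the colour of that edge. So by (a), for inner $j$, the entries $z'$ along row $j$ define one observable $z_j$. The entries $z$ along column $j$ define the same observable, because $C_{jj}$ is diagonal.

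Both $z_i$ and $z_j$ are functions of the tile at $(i,j)$. Hence they commute, and their joint values lie in $C_{ij}$. Consequently $V'$ is the direct sum of joint eigenspaces indexed by the solutions, that is, by the tiles $t'\in\tau_{k+1}$. Let $e'_{t'}$ be the projections onto them, and define $W'_c,E'_c,S'_c,N'_c$ accordingly.

The projection on which the $E$ edge of $(Q-1,j)$ is open is $X^*X$, for every $j$. Taking $j=1$ and using (c), we get $X^*X=\sum_{c\text{ open}}E'_c$. The other three sides are similar. So on $e'_{t'}V'$ the tile at each position $q$ is $\hat t'(q)$. By (R2), $X$ and $X^*$ intertwine the value on the $E$ edge of $(Q-1,j)$ with the value on the $W$ edge of $(0,j)$, for every $j$. These values spell the colours of $t'$, so $XE'_c=W'_cX$ and $E'_cX^*=X^*W'_c$. The same holds for $Y$, and the remaining relations are inherited from $V$. Thus $V'$ is an $R(\tau_{k+1})$-module.

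Let $q$ be a position and $p\in\Z^2$. Write $q+p=Qp'+q'$, where $q'$ is a position. Then $e_t(p)$ preserves $V_q$ and acts on it as
\begin{equation}\label{lift}
\sum_{t'\,:\ \hat t'(q')=t}e'_{t'}(p').
\end{equation}

\emph{Step 3: induction.} We show by induction on $r\geq1$, for all $k$ at once, that the $e_t(p)$ with $|p|\le r$ commute.

Let $r=1$. We claim that \eqref{lift} lies in the span of the $e'_{t'}$, which is a commutative algebra. This is clear if $p'=0$. If $p'=(1,0)$, then $q'$ is in column $0$. By (b), the tile $\hat t'(q')$ depends only on $W(t')$ and on the flags of $S(t')$ and $N(t')$. So \eqref{lift} is a sum of terms
$$X^*W'_c\,g\,X=E'_c\,X^*X\,g,$$
where $g$ is a polynomial in $Y^*Y$ and $YY^*$. These terms lie in the span. If $p'=(1,1)$, then $q'=(0,0)$, and $\hat t'(q')$ depends only on the flags of $W(t')$ and $S(t')$. Both are open on the image of $XY$, so \eqref{lift} is $0$ or $X^*XY^*Y$. The other directions are symmetric.

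If $r\ge2$, then $|p'|\le\lceil r/Q\rceil<r$ in \eqref{lift}, and the induction hypothesis for $\tau_{k+1}$ applies.
\end{proof}

From now on a tiling means a tiling by $\tau_0$, unless stated otherwise. Put $L_k=Q_0\cdots Q_{k-1}$.

\begin{lemma}\label{tilings}
\begin{enumerate}
\item[(1)] If $M$ halts at step $h$, there are finitely many tilings up to translation. They are all finite, and one of them has at least $h$ cells. If $M$ does not halt, there are finite tilings of arbitrarily large width.
\item[(2)] Every neighbourhood of finite radius in a tiling also occurs in a finite tiling.
\item[(3)] For every $k$ there is a local function $\kappa$ from cells to $(\Z/L_k)^2$ such that $\kappa(q+p)=\kappa(q)+p$ whenever $q$ and $q+p$ are cells.
\end{enumerate}
\end{lemma}
\begin{proof}
A tiling by $\tau_j$ is either a framed block or the substitution of a tiling by $\tau_{j+1}$. So, for each $k$, every tiling is obtained by repeated substitution either from a tiling by $\tau_k$ or from a framed block of $\tau_j$ with $j<k$. Call tilings of the second kind \emph{$k$-small}. They are finite, and there are finitely many of them up to translation.

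(1) If $M$ halts at step $h$, then $\tau_h$ is empty and all tilings are $h$-small. If $M$ does not halt within $k$ steps, then $\tau_k$ has a block: take the positions $\{Q_k-1,0\}^2$, with all values $0$ and all edges open. Framing it and substituting gives a finite tiling of width at least $L_k\geq k+1$.

(2) Consider a neighbourhood of radius $\rho$ in an infinite tiling, and take $L_k>2\rho$. The tiling comes from a tiling by plain tiles of $\tau_k$, which has at least two rows and two columns. The neighbourhood lies in the part that comes from some $2\times2$ subarray $b$, and $b$ is a block. Substituting in $\omega_b$ gives a finite tiling with the same neighbourhood, since no cells are added on the closed sides of $b$.

(3) In a $k$-small tiling, let $\kappa$ be the offset from the lower left cell. In any other tiling, let $\kappa$ be the offset inside the $L_k\times L_k$ square that comes from one tile of $\tau_k$. A bounded neighbourhood shows whether the tiling is $k$-small. If it is not, a bounded neighbourhood determines the tiles of $\tau_1,\dots,\tau_k$ above the cell, one level after another, together with their squares.
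\end{proof}

\paragraph{The group.}
Let $R=R(\tau_0)$, let $\nu$ be given by Lemma \ref{eff}, and define
$$A=\Mat_\nu(R),\qquad G_M=\St_5(A).$$
A finite presentation of $G_M$ is computable from $M$. By Lemmas \ref{faithful} and \ref{commute}, $A$ is the algebra of local operators with $\nu$ basis vectors in each cell. Likewise $\Mat_5(A)$ is the algebra of local operators with $5\nu$ basis vectors in each cell.

\begin{lemma}\label{inj}
The homomorphism $\pi:G_M\to\GL_5(A)$ is injective.
\end{lemma}
\begin{proof}
Take $L=L_k$ and $\kappa$ as in Lemma \ref{tilings}(3), and extend $\kappa$ from each tiling to the whole plane. Draw a vertical line wherever the first coordinate of $\kappa$ passes from $-1$ to $0$. These lines cut each tiling into pieces, which form the family $\cS$ of vertical \emph{strips}. For $0\le\delta\le L/2$, the cells in the $\delta$ columns on either side of a line form a \emph{band}, and $\cB_\delta$ is the family of bands. Horizontal strips and bands are defined in the same way.

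The family $\cP\wedge\cP'$ consists of the non-empty intersections of a piece of $\cP$ with a piece of $\cP'$. Below, a \emph{family} is a finite meet of families of strips and bands, possibly for different $L$. This includes the trivial family, in which each tiling is a single piece.

Let $A(\cP)$ consist of the operators in $A$ whose non-zero coefficients join cells of a common piece of $\cP$. Put
$$\Gamma(\cP)=\langle s_{ij}(a):a\in A(\cP)\rangle\le G_M,\qquad H(\cP)=\GL_5(A)\cap\big(1+\Mat_5(A(\cP))\big).$$
Then $\pi(\Gamma(\cP))\le H(\cP)$ and $H(\cP)\cap H(\cP')=H(\cP\wedge\cP')$. Call $\cP$ \emph{good} if $\pi:\Gamma(\cP)\to H(\cP)$ is bijective.

\emph{Step 1: a family with pieces of bounded size is good.} Let $B_\rho$ consist of the operators in $A(\cP)$ whose matrix on a piece depends only on the $\rho$-neighbourhood of that piece. For large $\rho$ this is a finite product of full matrix algebras over $\F$, one for each neighbourhood that occurs. The algebra $A(\cP)$ is the increasing union of the $B_\rho$. So $\Gamma(\cP)$ is the union of the images of the groups $\St_5(B_\rho)$, and $H(\cP)$ is the union of the groups $\GL_5(B_\rho)$, extended by the identity outside the pieces. Theorem \ref{ss} gives the claim.

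\emph{Step 2: cutting a word.} Let $w\in\Gamma(\cP)$ be a product of $m$ generators $s_{ij}(a)$, where each $a\in A(\cP)$ has range at most $\rho$. Take strips and bands, in either direction, with $L>2m\rho$. We claim that
\begin{equation}\label{cut}
w\in\Gamma(\cP\wedge\cS)\,\Gamma(\cP\wedge\cB_{m\rho}).
\end{equation}
Suppose that the product of the first $n<m$ letters is $w_1w_2$, with $w_1\in\Gamma(\cP\wedge\cS)$ and $w_2\in\Gamma(\cP\wedge\cB_{n\rho})$. Let $s_{ij}(a)$ be the next letter. Split $a=a_1+a_2+a_3$ as follows. The part $a_3$ consists of the coefficients that cross a line. Of the others, $a_2$ consists of those with at least one end in a band of $\cB_{n\rho}$, and $a_1$ is the rest.

Then $a_1,a_2\in A(\cP\wedge\cS)$ and $a_2,a_3\in A(\cP\wedge\cB_{(n+1)\rho})$. By Lemma \ref{comm}, with $e$ the projection onto the bands of $\cB_{n\rho}$, the element $s_{ij}(a_1)$ commutes with $w_2$. Hence
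$$w_1w_2\,s_{ij}(a)=\big(w_1s_{ij}(a_1+a_2)\big)\big(s_{ij}(a_2)^{-1}w_2\,s_{ij}(a_2)\,s_{ij}(a_3)\big),$$
and \eqref{cut} follows by induction.

Write $\cB=\cB_{m\rho}$, and suppose that $\cP\wedge\cS$, $\cP\wedge\cB$ and $\cP\wedge\cS\wedge\cB$ are good. Then $\pi(w)=1$ implies $w=1$. Indeed, write $w=w_1w_2$ as in \eqref{cut}. The matrix $\pi(w_1)=\pi(w_2)^{-1}$ lies in $H(\cP\wedge\cS\wedge\cB)$, so it equals $\pi(w_3)$ for some $w_3\in\Gamma(\cP\wedge\cS\wedge\cB)$. Injectivity on $\Gamma(\cP\wedge\cS)$ and on $\Gamma(\cP\wedge\cB)$ gives $w_1=w_3=w_2^{-1}$.

\emph{Step 3: a non-empty meet $\cP$ of horizontal families is good.} The pieces of $\cP$ have bounded height. So injectivity follows from Step 2 with vertical lines, together with Step 1.

For surjectivity, let $g\in H(\cP)$, and let $\rho$ bound the ranges of $g$ and $g^{-1}$. Take vertical lines with $L>2\rho$. Fix a piece of $\cP$ and a line. The space spanned by the piece splits as $V_-\oplus V_+$, the parts to the left and right of the line. Let $K=K_-\oplus K_+$ be the part within $\rho$ columns of the line. Write $V_-=V_{--}\oplus K_-$ and $V_+=K_+\oplus V_{++}$, where $V_{--}$ and $V_{++}$ are spanned by the remaining cells.

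The bound on the ranges gives $V_{--}\subseteq gV_-\subseteq V_{--}\oplus K$, and similarly on the right. Hence
$$gV_-=V_{--}\oplus K_1,\qquad gV_+=K_2\oplus V_{++},\qquad K=K_1\oplus K_2,$$
where $K_1=\{v\in K:g^{-1}v\in V_-\}$ and $K_2=\{v\in K:g^{-1}v\in V_+\}$. These subspaces depend only on a bounded neighbourhood of the cells of $K$.

In a finite tiling $\dim gV_-=\dim V_-$, and so $\dim K_1=\dim K_-$. By Lemma \ref{tilings}(2), the last equality holds in every tiling. We can therefore choose an automorphism of $K$ that takes $K_1$ to $K_-$ and $K_2$ to $K_+$ and depends only on that bounded neighbourhood. These automorphisms, for all pieces and lines, form an element $g'\in H(\cP\wedge\cB_\rho)$. The product $g'g$ preserves both sides of every line, so it lies in $H(\cP\wedge\cS)$. By Step 1, both $g'$ and $g'g$ lie in $\pi(\Gamma(\cP))$. Hence so does $g$.

\emph{Step 4.} Apply Step 2 to the trivial family, with horizontal lines. The three families that occur are good by Step 3. So $\pi$ is injective on $G_M$.
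\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $1\neq w\in G_M$. By Lemma \ref{inj}, the local operator $\pi(w)-1$ is not zero. By Lemma \ref{tilings}(2) it is not zero on some finite tiling. The action on that tiling is a homomorphism from $G_M$ to a finite group in which $w$ survives. So $G_M$ is residually finite.

A finite tiling with $m$ cells is recognized by a local function. It therefore contributes a direct factor $\Mat_{\nu m}(\F)$ to $A$. By Theorem \ref{ss}, it contributes a subgroup $\GL_{5\nu m}(\F)$ to $\pi(G_M)\cong G_M$.

If $M$ halts at step $h$, then $A$ is finite by Lemma \ref{tilings}(1), and so is $G_M$. Some tiling has $m\ge h$ cells, so $|G_M|\ge h$.

If $M$ does not halt, then $m$ is unbounded, and $G_M$ contains every finite group. The powers $1,x,\dots,x^{n-1}$ are linearly independent on a tiling of width $n$. So $x$ generates a copy of $\F[t]$ in $A$, and $\pi(G_M)$ contains the group $\SL_5(\F[t])$ generated by its elementary matrices.

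Finally, McKinsey's algorithm solves the word problem in all the groups $G_M$. An algorithm as in Question 1 would thus solve the halting problem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{insep}]
Fix disjoint, recursively enumerable, recursively inseparable sets $\mathcal N_0$ and $\mathcal N_1$; see \cite{rogers} for these and for the recursion theorem. By the recursion theorem we can compute, from $n\in\mathbb N$ and $\epsilon\in\{0,1\}$, a machine $M(n,\epsilon)$ that behaves as follows. It waits until $n$ appears in one of the two sets. If $n\in\mathcal N_\epsilon$, it halts. If $n\in\mathcal N_{1-\epsilon}$, it computes the order of $G_{M(n,1-\epsilon)}$ by coset enumeration, prints a string longer than this order, and halts.

Let $n\in\mathcal N_\epsilon$. Then $M(n,\epsilon)$ halts, so $G_{M(n,\epsilon)}$ is finite. Hence $M(n,1-\epsilon)$ also halts, after more than $|G_{M(n,\epsilon)}|$ steps. By Theorem \ref{main}(1), both groups are finite and $G_{M(n,\epsilon)}$ is the smaller one.

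For every $n$, the groups $G_{M(n,0)}$ and $G_{M(n,1)}$ are residually finite. So an algorithm as in the statement would halt on all these pairs. The numbers $n$ for which it declares the first group smaller would form a recursive set that contains $\mathcal N_0$ and misses $\mathcal N_1$. This is impossible.
\end{proof}

\end{document}
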